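# The sum–product conjecture holds up to bounded dilation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ there is an integer $m$ such that, for every large finite $A\subset\mathbb C$, one of the sets $AA,\ A+A,\ A+2\cdot A,\dots,A+m\cdot A$ has at least $|A|^{2-\varepsilon}$ elements. The same holds for one of the sets $A(A+j)$, $0\le j\le m$, and there is a $k$-fold version with exponent $k-\varepsilon$. These exponents are optimal. For the first statement, the recent disproof of the real sum–product conjecture shows that $m$ must depend on $\varepsilon$. The proof uses only Shannon entropy and elementary properties of heights.

## 1. Introduction

Write $j\cdot A=\{ja:a\in A\}$. Let $kA$ and $A^{(k)}$ be the $k$-fold sum set and product set of $A$.

Liu and Shen [LS] proved that three discretized statements are equivalent: the sum–product theorem, growth for products of shifts, and a non-trivial intersection bound for pencils. Each gains a small $\epsilon_0$ over the trivial exponent. They also conjectured that radial projections from a sufficiently rich set of pins lose nothing at all. This paper proves estimates of that lossless kind for finite sets.

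### Previous results

Erdős and Szemerédi [ES] conjectured that $\max(|A+A|,|AA|)\ge|A|^{2-o(1)}$, and more generally that $\max(|kA|,|A^{(k)}|)\ge|A|^{k-o(1)}$.

* **Lower bounds.** Solymosi [So] proved the exponent $4/3$. The latest improvements are $4/3+10/4407$ [Cu] and $135/101$ [ZWZ]. Nothing better is known for integers.
* **Shifts.** For $|A(A+1)|$, Garaev and Shen [GS] proved the exponent $5/4$, and Stevens and Warren [SW] proved $49/38$. With $|A|$ shifts to choose from, one gets $3/2$ [MRS]. See also [FHZ].
* **Near-quadratic bounds.** These were known when $|A+A|\le|A|^{1+o(1)}$ [ER] or $|AA|\le|A|^{1+o(1)}$ [BC, Mu].
* **Many sums and products.** Bourgain and Chang [BC] proved for integers that the $k$-fold exponent tends to infinity. It is $\gg\log k/\log\log k$ by [PZ]. Mudgal [Mu] extended unbounded growth beyond the integers, using [GGMT] and the subspace theorem.
* **Counterexamples.** Bloom, Sawin, Schildkraut and Zhelezov [BSSZ] disproved both conjectures over $\mathbb R$, where the $k$-fold exponent is $O(\log k/\log\log k)$. Roche-Newton, Schildkraut and Warren [RSW] showed that $AA$ and $A(A+1)$ can both have size $O(|A|^{2-c})$.

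### New results

We show that the conjectured exponents are correct once boundedly many dilates or shifts are allowed.

**Theorem 1.** *For every $\varepsilon>0$ and $k\ge2$ there are $m$ and $N_0$ such that every finite $A\subset\mathbb C$ with $|A|\ge N_0$ satisfies*

$$\max\Big(|AA|,\ \max_{1\le j\le m}|A+j\cdot A|\Big)\ge|A|^{2-\varepsilon},\tag{a}$$

$$\max_{0\le j\le m}|A(A+j)|\ge|A|^{2-\varepsilon},\tag{b}$$

$$\max\Big(|A^{(k)}|,\ \max_{1\le j_2,\dots,j_k\le m}|A+j_2\cdot A+\dots+j_k\cdot A|\Big)\ge|A|^{k-\varepsilon}.\tag{c}$$

All dilates and shifts here are integers. To my knowledge, all three statements are new even for $A\subset\mathbb Z$.

No fixed $m$ gives (a) for every $\varepsilon$. Indeed, [BSSZ, Corollary 1.3] provides arbitrarily large real sets with $|A+A|\le|A|^{1+\eta}$ and $|AA|\le|A|^{2-c\eta}$. For $\eta=1/(2m+2)$, Plünnecke's inequality gives $|A+j\cdot A|\le|A|^{3/2}$ for all $j\le m$.

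Part (c) implies $\max(|A^{(k)}|,|hA|)\ge|A|^{k-\varepsilon}$ with $h=km$. This is the Bourgain–Chang theorem over $\mathbb C$ with the optimal number of multiplications.

Theorem 1 follows from an asymmetric statement: any power saving in a product set forces almost maximal additive growth.

**Theorem 2.** *For every $\varepsilon>0$ there are $m$ and $N_0$ with the following property. Let $N\ge N_0$, and let $A,B,C\subset\mathbb C$ be non-empty sets of size at most $N$, with $0\notin A\cup B$ and*

$$|AB|\le N^{-\varepsilon}|A||B|.$$

*Then $|j\cdot A+C|\ge N^{-\varepsilon}|A||C|$ for some $1\le j\le m$. If $0\notin C$, then also $|(A+j)C|\ge N^{-\varepsilon}|A||C|$ for some $1\le j\le m$.*

Replacing both $B$ and $C$ by $\{1/b:b\in B\}$ gives a radial projection theorem.

**Corollary.** *If $N\ge N_0$ and $A,B\subset\mathbb R\setminus\{0\}$ have size at most $N$, then one of the fixed pins $(-j,0)$, $0\le j\le m$, sees $A\times B$ in at least $N^{-\varepsilon}|A\times B|$ directions.*

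This is a finite analogue, for Cartesian products, of the conjecture in [LS]. For general finite sets $E$ it is false: every pin in a fixed finite subset of $\mathbb Z^2$ can see only $O(|E|^{2/3})$ directions [RW].

The bound on $m$ is effective but of tower type. The original conjecture for integers, with $m=1$, is not settled here, and no discretized estimate is claimed.

### The incidence theorem

All random variables below take finitely many values, and $H$ denotes Shannon entropy. Define

$$\operatorname{guess}_R(\gamma\mid F)=\max_{\mathcal L}\ \mathbb P\big(\gamma\in\mathcal L(F)\big),$$

where $\mathcal L$ assigns a list of at most $R$ values to each value of $F$.

**Theorem 3.** *For every $\varepsilon\in(0,1)$ there are a finite set $J$ of positive integers and a number $N_0$ with the following property. Let $(x,y,\gamma)\in\mathbb C^2\times\mathbb C^*$ and $S\in\mathbb C^*$ be independent. Suppose that $(x,y,\gamma,S)$ takes at most $N$ values, where $N\ge N_0$, and that $y$ takes $N_y$ values. Then*

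$$\mathbb E_{j\in J}\,H(x\mid\gamma,\ y+j\gamma x)\ \le\ \varepsilon\log N+2\operatorname{guess}_{N^\varepsilon}(\gamma\mid x,y,\gamma S)\,\log N_y .$$

The left side measures the number of points on the line of slope $-j\gamma$ through $(x,y)$. The guessing probability is small when each point has many slopes that multiplicative noise $S$ makes hard to distinguish. The theorem says that such lines cannot be rich.

To prove it, we split the distribution into pieces that expand under resampling (§3). Examining one absolute value at a time shows that the slopes in a non-degenerate piece have bounded height (§4). A new large prime then rules out bounded height (§5). Section 6 assembles the proof, and §7 constructs $S$ and deduces Theorems 1 and 2.

Several ideas come from elsewhere. The lines used in §7 are essentially those of Elekes [El]. Studying an extremal configuration at all places of a number field, with random grids at the complex places, follows [OA]. Optimizing an entropy functional is in the spirit of [GGMT]. The principle that directions spread over many scales cannot all be exceptional appears in [OS, CSWZ].

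## 2. Preliminaries

Logarithms are natural, $n=\log N$, and $h_2$ is the binary entropy function. We use two standard inequalities.

* **Fano.** If $Z,Z'$ take values in a set of size $Q\ge 2$ and $e=\mathbb P(Z\ne Z')$, then $H(Z\mid Z')\le h_2(e)+e\log(Q-1)$.
* **Kaimanovich–Vershik [KV].** For independent $U_1,U_2,U_3$ in an abelian group,

$$H(U_1+U_2+U_3)-H(U_2+U_3)\le H(U_1+U_3)-H(U_3).\tag{2.1}$$

Extra information can only increase a guessing probability. Also, $\operatorname{guess}_R(\gamma\mid F,Z)$ is the average over $z$ of $\operatorname{guess}_R(\gamma\mid F)$ computed conditionally on $Z=z$.

**Lemma 4.** *For $R>1$,*

$$\operatorname{guess}_R(\gamma\mid F,Z)\le\operatorname{guess}_{R^2}(\gamma\mid F)+\frac{I(\gamma;Z\mid F)+1}{\log R}.$$

*Proof.* Fix lists $\mathcal L(F,Z)$ of size at most $R$. The values with $\mathbb P(\gamma\mid F)\ge R^{-2}$ form lists of size at most $R^2$. It therefore suffices to bound the probability of

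$$E=\{\gamma\in\mathcal L(F,Z),\ \mathbb P(\gamma\mid F)<R^{-2}\}.$$

Under the law that makes $\gamma$ and $Z$ conditionally independent given $F$, this event has probability at most $1/R$. Data processing for relative entropy gives $I(\gamma;Z\mid F)\ge\mathbb P(E)\log R-\log2$. ∎

Let $K$ be a number field and let $\ell$ be a prime or $\infty$. A *place* $v\mid\ell$ will mean an embedding of $K$ into $\overline{\mathbb Q}_\ell$, or into $\mathbb C$ if $\ell=\infty$. It induces an absolute value $|\cdot|_v$, with $|\ell|_v=1/\ell$ for prime $\ell$. The height is

$$h(a)=\sum_\ell\mathbb E_{v\mid\ell}\log^+|a|_v .$$

The product formula gives $h(1/a)=h(a)$, and the triangle inequality gives $h(a-b)\le h(a)+h(b)+\log2$. Hence, for $a\ne b$ and any prime $p$,

$$\mathbb P_{v\mid p}\big(|a-b|_v\le1/p\big)\le\frac{h(a)+h(b)+1}{\log p}.\tag{2.2}$$

A non-zero integer $j$ with $|j|\le M$ satisfies $1/M\le|j|_v\le M$ at every place. No constant below depends on $K$.

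## 3. Stable configurations

A *configuration* is the law $\mathbb P$ of a random variable $\omega=(x,y,\gamma,S)\in K^2\times(K^*)^2$ in which $S$ is independent of $(x,y,\gamma)$. Its *size* is the size of its support. Put

$$L_j=(\gamma,\ y+j\gamma x,\ S),\qquad F=(x,\ y,\ \gamma S).$$

A function $Z$ of $\omega$ is *admissible* if each of its level sets is the product of a set of values of $(x,y,\gamma)$ and a set of values of $S$. The conditional laws $\mathbb P_z=\mathbb P(\,\cdot\mid Z=z)$, called *pieces*, are then configurations.

For a finite set $J$ of positive integers and $0<\delta<1$, define

$$\operatorname{cost}_J(Z)=H(Z\mid F)+\mathbb E_{j\in J}H(Z\mid L_j),$$

$$\operatorname{gain}_{J,\delta}(Z)=\delta H(Z)-\operatorname{cost}_J(Z),$$

$$D_{J,\delta}(\mathbb P)=\max_{Z\text{ admissible}}\operatorname{gain}_{J,\delta}(Z)\ \in\ [0,\delta H(\omega)].$$

Call $\mathbb P$ *$(J,\delta)$-stable* if $D_{J,\delta}(\mathbb P)=0$.

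If $\hat Z$ refines $Z$, the chain rule shows that the cost of $\hat Z$ is the cost of $Z$ plus the average cost of $\hat Z$ on the pieces of $Z$. The same holds for gains. Consequently, for admissible $Z$,

$$\operatorname{cost}_J(\hat Z)\le\operatorname{cost}_J(Z)+2H(\hat Z\mid Z),\tag{3.1}$$

$$\mathbb E_zD_{J,\delta}(\mathbb P_z)\le D_{J,\delta}(\mathbb P)-\operatorname{gain}_{J,\delta}(Z).\tag{3.2}$$

In particular, the pieces of a maximizer are stable.

We resample $\omega$ in two ways.

* **Line move.** Choose $j\in J$ uniformly and independently of $\omega$. Let $\omega'$ be a conditionally independent copy of $\omega$ given $(j,L_j)$. Then $\gamma'=\gamma$, $S'=S$ and $y-y'=-j\gamma(x-x')$. Given $j$, the law of $\omega'$ is $\mathbb P$, so $j$ is also independent of $\omega'$.
* **Slope move.** Let $\omega''$ be a conditionally independent copy of $\omega$ given $F$. This fixes $x$, $y$ and $\gamma S$.

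Both $(\omega,\omega')$ and $(\omega,\omega'')$ are exchangeable. Write $Z'=Z(\omega')$ and $Z''=Z(\omega'')$. For the rest of this section, $\mathbb P$ is $(J,\delta)$-stable.

**Lemma 5.** *For $0<\theta\le1/2$ there is $\eta(\delta,\theta)>0$ with the following property. Let $Z$ be a function of $(x,y,\gamma)$, or a function of $S$. If $\mathbb P(Z\ne Z')$ and $\mathbb P(Z\ne Z'')$ are at most $\eta(\delta,\theta)$, then $Z$ takes some value with probability at least $1-\theta$.*

*Proof.* Otherwise some union of level sets has probability in $[\theta/2,1-\theta]$. Let $V$ be its indicator. By conditional independence and Fano's inequality,

$$\operatorname{cost}_J(V)\le H(V\mid V'')+H(V\mid V')\le2h_2(\eta).$$

Stability gives $\delta h_2(\theta/2)\le2h_2(\eta)$, which is false for small $\eta$. ∎

Fix a place, a coordinate $w\in\{x,y\}$ and $0<\kappa\le1/8$. Let $\rho_\kappa(w)$ be the least $t\ge0$ such that the closed ball of radius $t$ about the point $w$ has mass at least $\kappa$ under the law of that coordinate. Call the line move *$(w,\kappa)$-short* if

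$$|w-w'|<\kappa^*\max\big(\rho_\kappa(w),\rho_\kappa(w')\big),$$

where $\kappa^*=1$ at a non-archimedean place and $\kappa^*=\kappa$ at an archimedean place. Put

$$\phi(\kappa)=\frac1\delta\Big(6\sqrt\kappa+\frac4{\log(1/\kappa)}\Big),$$

which tends to $0$ with $\kappa$.

**Lemma 6.** *Let $G$ be an event determined by $(x,y,\gamma)$ on which $\rho_\kappa(w)>0$. Let $e$ be the probability that $\omega,\omega'\in G$ and the move is not $(w,\kappa)$-short. Then*

$$\mathbb P(G)\le2\sqrt e/\delta+\phi(\kappa).$$

*Proof.* We first partition the values $w$ with $\rho_\kappa(w)>0$ into cells of mass less than $\kappa$, so that a short move between different cells has probability at most $8\kappa$.

At a non-archimedean place, take the open balls of radius $\rho_\kappa(w)$ about $w$. The function $\rho_\kappa$ is constant on each such ball. So these balls form a partition, and no short move leaves its cell.

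At an archimedean place, take a uniformly translated dyadic grid in $\mathbb C$ whose largest side exceeds the diameter of the support. The cells are the maximal squares of mass less than $\kappa$. The square containing $w$ with side in $(\rho_\kappa(w)/4,\rho_\kappa(w)/2]$ has mass less than $\kappa$. It misses a given point within distance $\kappa\rho_\kappa(w)$ of $w$ with probability at most $8\kappa$. Hence some translate works.

Merge the cells into at most $2/\kappa$ classes, each of mass at most $2\kappa$. Let $Z$ be the class of $w$ on $G$, and a separate symbol off $G$. Then

$$H(Z)\ge\mathbb P(G)\log\frac1{2\kappa},\qquad H(Z\mid F)\le\log2.$$

Given $(j,L_j)$, let $s$ be the conditional probability of $G$. Let $t$ be the conditional probability that $Z\ne Z'$, given also that $\omega,\omega'\in G$. By Fano's inequality, the entropy of $Z$ on this fibre is at most $2\log2+st\log(2/\kappa)$. Since $\mathbb E\,s^2t\le e+8\kappa$, we have $\mathbb E\,st\le\sqrt{e+8\kappa}$. Stability now gives

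$$\delta\,\mathbb P(G)\log\frac1{2\kappa}\le3\log2+\sqrt{e+8\kappa}\,\log\frac2\kappa .$$

This implies the claim, because $\kappa\le1/8$. ∎

## 4. Stable configurations have slopes of bounded height

Given $J$, put $M=\max J$. Call a place *good* if it lies above a prime larger than $M$, and *bad* otherwise.

**Proposition 7.** *Given $\varepsilon,\delta\in(0,1)$, there are $q\ge 2$ and $\kappa_0$, with $\phi(\kappa_0)\le1/10$, such that for every $J$ with $|J|\ge q$ there is $H_0>0$ with the following property. Let $N$ be large, and let $\mathbb P$ be a $(J,\delta)$-stable configuration of size at most $N$ with $H(y)\ge\varepsilon n$. Then:*

1. *There is $\gamma_0\in K^*$ such that $\mathbb E\,h(\gamma/\gamma_0)\le H_0$, and $|\gamma/\gamma_0|_v=1$ identically at every good place.*
2. *At every good place $v$ there are $y_v\in K$ and $\sigma_v>0$ such that, with probability at least $0.99$, we have $|y-y_v|_v\le\sigma_v$ and $\rho_{\kappa_0}(y)=\sigma_v$.*

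*Proof.* Set

$$\theta=\frac{e^{-30/\delta}}{100},\qquad\theta_1=\min\Big(\frac{\eta(\delta,\theta)}5,\frac\varepsilon2,\frac1{100}\Big),\qquad\eta_1=\min\Big(\frac{\eta(\delta,\theta_1)}2,\theta_1\Big).$$

We choose $\kappa_0>\kappa_1>\kappa_2>1/q$ in this order, each sufficiently small in terms of the earlier constants. They depend only on $\varepsilon$ and $\delta$.

Fix a place. Put $c=1$ if it is good, and $c=8M^3/\kappa_2$ if it is bad. Write

$$a_i=|\gamma|\,\rho_{\kappa_i}(x),\qquad b_i=\rho_{\kappa_i}(y),\qquad t=\max(a_2,b_2).$$

**Step 1: comparing the coordinates.** We claim that

$$\mathbb P(b_2>ca_1)\le\frac{\phi(\kappa_2)}{\kappa_1},\qquad\mathbb P(a_1>cb_0)\le\frac{\phi(\kappa_1)}{\kappa_0}.\tag{4.1}$$

For $u\in K$, let $G_u=\{c|\gamma||x-u|<b_2\}$. If $\omega,\omega'\in G_u$ and the place is bad, then

$$|y-y'|=|j\gamma||x-x'|<\frac{2M}c\max(b_2,b_2').$$

At a good place the ultrametric inequality gives the same bound with $1$ in place of $2M/c$. In both cases the move is $(y,\kappa_2)$-short. Lemma 6 gives $\mathbb P(G_u)\le\phi(\kappa_2)$.

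Now choose $u$ independently with the law of $x$. If $b_2>ca_1$, then $\omega\in G_u$ with probability at least $\kappa_1$ over $u$. This proves the first inequality. The second follows in the same way from the events $\{c|y-u|<a_1\}$, within which every move is $(x,\kappa_1)$-short.

**Step 2: using the dilates.** We claim that

$$\mathbb P\big(|y-y'|>ct\big)\le\frac1{q\kappa_2^2}.\tag{4.2}$$

Choose $x_0$ and $y_0$ with the laws of $x$ and $y$, independently of each other and of everything else. Put $U=y'-y_0$ and $V=\gamma(x'-x_0)$. Then $(U,V)$ is independent of $j$, and

$$U+jV=(y-y_0)+j\gamma(x-x_0).$$

Suppose $|y-y'|>ct$. With probability at least $\kappa_2^2$ over $(x_0,y_0)$, both $|y-y_0|$ and $|\gamma||x-x_0|$ are at most $t$. At a good place, this gives $|U+jV|\le t<|U|$. At a bad place, it gives $|U+jV|\le2Mt$ and $|U|>(c-1)t\ge4M^3t$. Thus

$$|U+jV|<|U|\ \ \text{(good place)},\qquad|U+jV|<\frac{|U|}{2M^2}\ \ \text{(bad place)}.$$

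For fixed $(U,V)$, at most one $j\in J$ satisfies this inequality. Indeed,

$$(j_2-j_1)U=j_2(U+j_1V)-j_1(U+j_2V),$$

and for $j_1\ne j_2$ the value $|j_2-j_1|$ equals $1$ at a good place and is at least $1/M$ at a bad place. So the inequality holds with probability at most $1/q$, which proves (4.2).

**Step 3: the scales agree.** If $c^2t<b_0$ and $|y-y'|\le ct$, then the move is $(y,\kappa_0)$-short. Lemma 6 and (4.2) give

$$\mathbb P(c^2t<b_0)\le\phi(\kappa_0)+\frac2{\delta\kappa_2\sqrt q}.\tag{4.3}$$

Choose the constants so that the four probabilities in (4.1)–(4.3) sum to at most $\eta_1$. Outside these events we have $t\le ca_1$, since $a_2\le a_1$. Therefore, with probability at least $1-\eta_1$,

$$c^{-3}b_0\le|\gamma|\,\rho_{\kappa_1}(x)\le cb_0\qquad\text{and}\qquad|y-y'|\le c^3b_0.\tag{4.4}$$

**Step 4: concentration.** If $b_0=0$ and (4.4) holds, then $y'=y$. By exchangeability, a line move changes the indicator of $\{b_0=0\}$ with probability at most $2\eta_1$. A slope move never changes it. By Lemma 5, $\mathbb P(b_0=0)$ is at most $\theta_1$ or at least $1-\theta_1$.

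At most $1/\kappa_0$ values of $y$ have $b_0=0$. So the second alternative gives $H(y)\le\log(2/\kappa_0)+\theta_1n<\varepsilon n$ for large $N$. Hence $\mathbb P(b_0=0)\le\theta_1$.

At a good place, (4.4) and exchangeability give $|y-y'|\le\min(b_0,b_0')$ with probability at least $1-2\eta_1$. In that event $b_0=b_0'$, and the closed balls of this radius about $y$ and $y'$ coincide. Apply Lemma 5 to the pair consisting of $b_0$ and this ball. The pair is constant with probability at least $1-\theta_1$, and its radius must be positive. This proves assertion 2.

Return to an arbitrary place. By (4.4), with probability at least $1-2\theta_1$, the number $\log|\gamma|$ lies in an interval of length $4\log c$ determined by $(x,y)$. So, with probability at least $1-4\theta_1$,

$$\big|\log|\gamma|-\log|\gamma''|\big|=\big|\log|S|-\log|S''|\big|\le4\log c.$$

Put $R=4\theta_1^{-1}\log c$. Round $\log|\gamma|$ using a randomly translated grid of mesh $R$; at a good place $R=0$ and we do not round. For some translate, a slope move changes the rounded value with probability at most $5\theta_1$. A line move never changes it. The same reasoning applies to $\log|S|$.

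Lemma 5 now gives constants $\alpha_1,\alpha_2$ such that the independent variables

$$f_1=\log|\gamma|-\alpha_1,\qquad f_2=\log|S|-\alpha_2$$

satisfy $\mathbb P(|f_i|>R)\le\theta$.

**Step 5: tails.** Let $\pi(u)=\mathbb P(\max(|f_1|,|f_2|)>u)$. We claim that

$$\pi(4u)\le\pi(u)/8\qquad\text{for all }u\ge R.\tag{4.5}$$

Suppose instead that $s=\pi(4u)>\pi(u)/8$. Then $0<s\le2\theta$. The variable

$$Z=\big(1_{|f_1|>4u},\ 1_{|f_2|>4u}\big)$$

is admissible, is determined by each $L_j$, and has $H(Z)\ge s\log(1/s)$.

The indicator $V=1_{|f_1+f_2|>2u}$ is determined by $F$, and $\mathbb P(V=1)\le\pi(u)\le8s$. If $V=0$ and $Z\ne(0,0)$, then both $|f_1|$ and $|f_2|$ exceed $u$. By independence, this has probability at most $64s^2$. Using $h_2(a)\le2\sqrt a$, we get

$$\operatorname{cost}_J(Z)\le H(Z\mid V)\le8s\log4+h_2(64s^2)+64s^2\log3\le30s.$$

Stability gives $\delta\log(1/s)\le30$, contradicting $s\le2\theta$. This proves (4.5).

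At a good place, take $u=R=0$. Then $\pi(0)=0$, so $|\gamma|$ is constant. At a bad place, (4.5) gives

$$\mathbb E|f_1|\le R+\sum_{i\ge0}4^{i+1}R\,8^{-i}=9R.$$

The bad places lie above at most $M$ values of $\ell$, and they all have the same $R$. So an independent copy $\tilde\gamma$ of $\gamma$ satisfies $\mathbb E\,h(\gamma/\tilde\gamma)\le18MR=:H_0$. A suitable value $\gamma_0$ of $\tilde\gamma$ gives assertion 1. ∎

## 5. A new prime rules out bounded height

Bounded height is not yet a contradiction: the counterexamples of [BSSZ] have bounded height. We now show that a configuration with many slopes per point cannot also be nearly stable for $p\cdot J$, where $p$ is a much larger prime.

**Proposition 8.** *Given $\varepsilon,\delta\in(0,1)$, let $q$ be as in Proposition 7, and put*

$$\alpha=(\delta/20)^2,\qquad\tau=\varepsilon\alpha\delta^3/32.$$

*For every $J$ with $|J|\ge q$ there is a prime $p>\max J$ such that the following holds for large $N$. If $\mathbb P$ is a $(J,\delta)$-stable configuration of size at most $N$ with*

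$$H(y)\ge\varepsilon n\qquad\text{and}\qquad D_{p\cdot J,\delta}(\mathbb P)\le\tau n,$$

*then $\operatorname{guess}_{N^\varepsilon}(\gamma\mid x,y)\ge1/2$.*

It is essential that $\tau$ does not depend on $J$.

*Proof.* Take $H_0$ from Proposition 7. Choose a prime $p>\max J$ so large that $\xi=(8H_0+1)/\log p$ satisfies

$$2e^{2/\tau}\xi^{\alpha/2}<1.\tag{5.1}$$

Replacing $(x,\gamma)$ by $(\gamma_0x,\gamma/\gamma_0)$ does not change the partitions defined by $L_j$ and $F$. We may therefore assume that $\mathbb E\,h(\gamma)\le H_0$, and that $|j\gamma|_v=1$ for all $j\in J$ and $v\mid p$.

Suppose the conclusion fails. Then $\mathbb P(\gamma\mid x,y)<N^{-\varepsilon}$ with probability more than $1/2$. By Markov's inequality, the event

$$G=\{\mathbb P(\gamma\mid x,y)<N^{-\varepsilon},\ h(\gamma)\le4H_0\}$$

has probability at least $1/4$.

For $v\mid p$, intersect $G$ with the event in assertion 2 of Proposition 7. The intersection has probability at least $1/5$. Applying Lemma 6 to it, with $w=y$ and $\kappa=\kappa_0$, gives

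$$\mathbb P\big(\omega\in G,\ |y'-y_v|_v\le\sigma_v,\ |y-y'|_v\ge\sigma_v\big)\ge\alpha.\tag{5.2}$$

**Choosing places.** Let $k=\lceil\tau n\rceil\le2\tau n$, and choose $v_1,\dots,v_k$ above $p$ independently at random. We abbreviate the subscript $v_i$ to $i$.

Let $\gamma_1\ne\gamma_2$ be values of $\gamma$ of height at most $4H_0$. By (2.2), the probability that $|\gamma_1-\gamma_2|_i\le1/p$ for at least $\alpha k/2$ indices is at most $2^k\xi^{\alpha k/2}$. There are at most $N^2\le e^{2k/\tau}$ such pairs. By (5.1), we can fix the places so that every such pair satisfies

$$\#\{i:|\gamma_1-\gamma_2|_i\le1/p\}<\alpha k/2.\tag{5.3}$$

**A partition of small entropy.** Let $B_i(u,r)$ denote a closed ball for $|\cdot|_i$. Define the following functions of $(x,y)$:

$$
\begin{aligned}
Z_0&=\{i:|y-y_{v_i}|_i\le\sigma_i\},\\
Z_1&=\big(Z_0,\ (B_i(x,\sigma_i))_{i\in Z_0}\big),\\
Z_2&=\big(Z_1,\ (B_i(y,\sigma_i/p))_{i\in Z_0}\big),\\
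Z_3&=\big(Z_2,\ (B_i(x,\sigma_i/p))_{i\in Z_0}\big).
\end{aligned}
$$

They are admissible and determined by $F$.

Let $j\in J$. Two points with the same $L_j$ have $|\Delta y|_i=|\Delta x|_i$. Two points with the same $L_{pj}$ have $|\Delta y|_i=|\Delta x|_i/p$. Hence $(L_j,Z_0)$ determines $Z_1$, $(L_{pj},Z_1)$ determines $Z_2$, and $(L_j,Z_2)$ determines $Z_3$. The hypotheses give

$$\delta H(Z_1)\le H(Z_0)\le k,\qquad\delta H(Z_2)\le H(Z_1)+\tau n,\qquad\delta H(Z_3)\le H(Z_2).$$

So $H(Z_3)\le2k/\delta^3\le\alpha\varepsilon n/8$. By Markov's inequality, there is a fixed set of at most $N^{\varepsilon/2}$ values that contains $Z_3$ with probability at least $1-\alpha/4$. The same is true of $Z_3'$.

**Recovering the slope.** Let $E$ be the event that $\omega\in G$ and that $|y-y'|_i\ge\sigma_i$ for at least $\alpha k/2$ indices $i\in Z_0'$. Averaging (5.2) over $i$ gives $\mathbb P(E)\ge\alpha/2$.

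We claim that on $E$, the data $(x,y,j,Z_3')$ determine $\gamma$. Take two outcomes in $E$ with the same data, with slopes $\gamma_1,\gamma_2$ and endpoints $(x_1',y_1'),(x_2',y_2')$. Subtracting their line equations gives

$$j(\gamma_1-\gamma_2)(x-x_1')=(y_1'-y_2')+j\gamma_2(x_1'-x_2').$$

For $i\in Z_0'$, the right side has $|\cdot|_i$ at most $\sigma_i/p$. For at least $\alpha k/2$ of these indices, $|x-x_1'|_i=|y-y_1'|_i\ge\sigma_i$. By (5.3), $\gamma_1=\gamma_2$.

It follows that, with probability at least $\alpha/4$, the slope $\gamma$ satisfies $\mathbb P(\gamma\mid x,y)<N^{-\varepsilon}$ and lies in a list of size at most $N^{\varepsilon/2}$ determined by $(x,y,j)$. Since $j$ is independent of $\omega$, this event has probability at most $N^{-\varepsilon/2}$. For large $N$ this is a contradiction. ∎

Replacing $x$ by $\lambda x$ shows that the same prime $p$ works for $\lambda\cdot J$, for every positive integer $\lambda$.

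## 6. Proof of Theorem 3

**The set $J$.** Put $\delta=\varepsilon^2/40$. Take $q$ and $\tau$ from Proposition 8 with parameters $(\varepsilon/2,\delta)$, and let $r=\lceil208/(\varepsilon\delta\tau)\rceil$. Define

$$J_0=\{1,\dots,q\},\qquad J_{i+1}=J_i\cup p_i\cdot J_i,\qquad J=J_r,$$

where $p_i>\max J_i$ is the prime that Proposition 8 assigns to $J_i$. Let $\Lambda_i$ be the set of products of subsets of $\{p_i,\dots,p_{r-1}\}$. For each $i$, the set $J$ is the disjoint union of the sets $\lambda\cdot J_i$ with $\lambda\in\Lambda_i$.

**Reduction to a number field.** Consider the $\mathbb Q$-algebra generated by:

* the values of $x,y,\gamma^{\pm1},S^{\pm1}$;
* the inverses of all non-zero differences of two values of any one of $x,\ y,\ \gamma,\ S,\ \gamma S,\ y+j\gamma x$, where $j\in J$.

This algebra is finitely generated, so its quotient by a maximal ideal is a number field. The quotient map is injective on the values of each listed variable. It therefore preserves both sides of the desired inequality, and we may assume that we have a configuration $\mathbb P$ as in §3.

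**Pigeonholing.** Write $\Psi(Q)=D_{Q,2\delta}(\mathbb P)\in[0,n]$. The numbers $\mathbb E_{\lambda\in\Lambda_i}\Psi(\lambda\cdot J_i)$, for $0\le i\le r$, lie in $[0,n]$. So for some $i<r$, the $i$-th number exceeds the next by at most $n/r$.

Fix this $i$ and put $p=p_i$. For $\lambda\in\Lambda_{i+1}$, put

$$Q=\lambda\cdot J_i,\qquad Q^+=Q\cup p\cdot Q,\qquad\Delta=\tfrac12\Psi(Q)+\tfrac12\Psi(p\cdot Q)-\Psi(Q^+).$$

Then $\mathbb E_\lambda\Delta\le n/r$.

**Decomposition.** Fix $\lambda$, and let $Z$ maximize

$$\operatorname{gain}_{Q^+,2\delta}=\tfrac12\operatorname{gain}_{Q,2\delta}+\tfrac12\operatorname{gain}_{p\cdot Q,2\delta}.$$

The two non-negative numbers $\Psi(Q)-\operatorname{gain}_{Q,2\delta}(Z)$ and $\Psi(p\cdot Q)-\operatorname{gain}_{p\cdot Q,2\delta}(Z)$ sum to $2\Delta$. Also $\operatorname{cost}_{Q^+}(Z)\le2\delta n$.

Refine $Z$ to $\hat Z$ by maximizing $\operatorname{gain}_{Q,\delta}$ on each piece. All pieces $\mathbb P_z$ of $\hat Z$ are $(Q,\delta)$-stable. The maximized gains are non-negative, so

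$$2\Delta\ge\operatorname{gain}_{Q,2\delta}(\hat Z)-\operatorname{gain}_{Q,2\delta}(Z)\ge\delta H(\hat Z\mid Z).$$

By (3.1) and (3.2),

$$\mathcal C:=\operatorname{cost}_{Q^+}(\hat Z)\le2\delta n+\frac{4\Delta}\delta,\qquad\mathbb E_zD_{p\cdot Q,\delta}(\mathbb P_z)\le\mathbb E_zD_{p\cdot Q,2\delta}(\mathbb P_z)\le\frac{6\Delta}\delta.\tag{6.1}$$

**Conclusion.** Let $g=\operatorname{guess}_{N^\varepsilon}(\gamma\mid F)$. By Proposition 8, each piece of $\hat Z$ has at least one of three properties.

1. $H(y)<\varepsilon n/2$.
2. $D_{p\cdot Q,\delta}>\tau n$. By (6.1), these pieces have total probability at most $6\Delta/(\delta\tau n)$.
3. $\operatorname{guess}_{N^{\varepsilon/2}}(\gamma\mid x,y)\ge1/2$. These pieces have total probability at most $2\operatorname{guess}_{N^{\varepsilon/2}}(\gamma\mid F,\hat Z)$. Since $I(\gamma;\hat Z\mid F)\le\mathcal C$, Lemma 4 bounds this by $2g+4(\mathcal C+1)/(\varepsilon n)$.

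On every piece, $H(y)\le\log N_y\le n$. Therefore

$$H(y\mid\hat Z)\le\frac{\varepsilon n}2+\frac{6\Delta}{\delta\tau}+2g\log N_y+\frac{4(\mathcal C+1)}\varepsilon.$$

The pair $(y,L_j)$ determines $x$, and $S$ is independent of $(x,y,\gamma)$. So

$$H(x\mid\gamma,y+j\gamma x)=H(x\mid L_j)\le H(\hat Z\mid L_j)+H(y\mid\hat Z).$$

Average over $j\in Q^+$, and use (6.1) and $\tau\le\varepsilon$. This gives

$$\mathbb E_{j\in Q^+}H(x\mid\gamma,y+j\gamma x)\le\frac{3\varepsilon n}4+2g\log N_y+\frac5\varepsilon+\frac{26\Delta}{\delta\tau}.$$

Finally, average over $\lambda$. The last term averages to at most $\varepsilon n/8$, and $5/\varepsilon\le\varepsilon n/8$ for large $N$. ∎

## 7. From small product sets to Theorem 3

It remains to find noise $S$ that hides almost everything about $W$ that the product $WX$ hides. The next lemma is written additively. It is related to Cohen's theorem on moderate doubling [Co]. Its proof uses the standard tensorization argument for strong data processing inequalities (see [AGKN]).

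**Lemma 9.** *For every $\eta\in(0,1)$ there is an integer $\nu$ with the following property. Let $W,X$ be independent variables in an abelian group, each of entropy at most $n$. Then there are variables $T,S$ such that:*

* *$(W,T,S)$ is independent of $X$;*
* *$S$ is conditionally independent of $W$ given $T$;*
* *$S$ is a sum of $\nu-1$ elements of the support of $W$;*
* *$I(W;\,T,W+S\mid W+X)\le\eta n$.*

*Proof.* Put $\beta=\eta/3$. Among variables $T$ with $(W,T)$ independent of $X$, choose one that maximizes

$$H(W\mid W+X,T)-\beta H(W\mid T).$$

This expression is the average of a continuous function of the conditional law of $W$. The graph of that function is compact, and so is its convex hull. Hence the maximum is attained by a finitely supported $T$.

Comparison with a constant variable gives

$$I(W;T\mid W+X)\le\beta I(W;T)\le\beta n.\tag{7.1}$$

If $(W,T,U)$ is independent of $X$, comparison with $(T,U)$ gives $I(U;W\mid W+X,T)\ge\beta I(U;W\mid T)$. Since $I(U;W\mid T)=I(U;W+X\mid T)+I(U;W\mid W+X,T)$, this says

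$$I(U;W+X\mid T)\le(1-\beta)\,I(U;W\mid T).\tag{7.2}$$

Let $W_1=W,W_2,\dots$ be conditionally independent copies of $W$ given $T$. Let $X_1,X_2,\dots$ be copies of $X$, independent of each other and of everything else. Put

$$\Sigma_a=W_1+\dots+W_a,\qquad\Xi_a=X_1+\dots+X_a,\qquad u_a=H(\Sigma_a\mid T).$$

By data processing, the chain rule and (7.2),

$$
\begin{aligned}
H(\Sigma_a+\Xi_a\mid T)-H(\Xi_a)&=I(\Sigma_a;\Sigma_a+\Xi_a\mid T)\\
&\le\sum_{i\le a}I(\Sigma_a,W_{<i},X_{<i};\ W_i+X_i\mid T)\\
&\le(1-\beta)\sum_{i\le a}I(\Sigma_a;W_i\mid W_{<i},T)\\
&=(1-\beta)u_a.
\end{aligned}
$$

Let $t=\lceil\beta^{-2}\rceil$. Repeated use of (2.1), conditionally on $T$, gives

$$u_{ta}\le H(\Sigma_{ta}+\Xi_a\mid T)\le an+t(1-\beta)u_a.$$

Dividing by $ta$ and iterating, we get

$$\frac{u_{t^i}}{t^i}\le(1-\beta)^in+\frac n{t\beta}.$$

So $u_\nu/\nu\le2\beta n$ for some $\nu=t^i$ depending only on $\beta$.

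Take $S=W_2+\dots+W_\nu$. The sequence $u_a$ is concave by (2.1), and $u_0=0$. Since $X$ is independent of $(W,T,S)$,

$$I(W;W+S\mid W+X,T)\le I(W;W+S\mid T)=u_\nu-u_{\nu-1}\le2\beta n.$$

Adding (7.1) completes the proof. ∎

### Proof of Theorem 2

We may assume $\varepsilon<1$. Let $X,W,Y$ be independent and uniform on $A,B,C$ respectively. A value of $WX$ and a value of $W$ determine the pair $(W,X)$. Hence

$$\operatorname{guess}_{N^{\varepsilon/2}}(W\mid WX)\le\frac{N^{\varepsilon/2}|AB|}{|A||B|}\le N^{-\varepsilon/2}.$$

Apply Lemma 9 in $\mathbb C^*$ with $\eta=\varepsilon^2/60$, keeping $Y$ independent of all other variables. For large $N$, Lemma 4 gives

$$\operatorname{guess}_{N^{\varepsilon/4}}(W\mid WX,T,WS)\le N^{-\varepsilon/2}+\frac{4(\eta n+1)}{\varepsilon n}\le\frac\varepsilon{12}.\tag{7.3}$$

Conditionally on each value of $T$, the variables $X,Y,W,S$ are independent and take at most $N^{\nu+3}$ values jointly. Apply Theorem 3 to each conditional law, with $N^{\nu+3}$ in place of $N$ and $\varepsilon/(4\nu+12)$ in place of $\varepsilon$. We use two substitutions:

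| $x$ | $y$ | $\gamma$ | noise | $y+j\gamma x$ |
|---|---|---|---|---|
| $WX$ | $Y$ | $1/W$ | $1/S$ | $jX+Y$ |
| $Y$ | $WXY$ | $W$ | $S$ | $W(X+j)Y$ |

In both rows, $(x,y)$ is a function of $(WX,Y)$, and $N_y\le N^3$. By (7.3), the guessing probability in Theorem 3 averages over $T$ to at most $\varepsilon/12$. So the right side of Theorem 3 averages to at most $\varepsilon n/4+\varepsilon n/2$.

Since $(X,Y)$ is independent of $(W,T)$, we obtain

$$\mathbb E_{j\in J}H(X\mid jX+Y)\le\varepsilon n,\qquad\mathbb E_{j\in J}H\big(Y\mid(X+j)Y\big)\le\varepsilon n.$$

Therefore some $j\in J$ satisfies

$$\log|j\cdot A+C|\ge H(jX+Y)=H(X,Y)-H(X\mid jX+Y)\ge\log(|A||C|)-\varepsilon n.$$

If $0\notin C$, then $Y$ and $(X+j)Y$ determine $X$, and the same computation applies to $(A+j)C$. Take $m=\max J$. ∎

### Proof of Theorem 1

After halving $\varepsilon$ and increasing $N_0$, we may remove $0$ from $A$. Parts (a) and (b) follow from Theorem 2 with $B=C=A$ and $N=|A|$.

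For (c), suppose $|A^{(k)}|<|A|^{k-\varepsilon}$. Then some $1\le i<k$ satisfies

$$|A^{(i+1)}|\le|A|^{1-\varepsilon/k}|A^{(i)}|.$$

Apply Theorem 2 with $B=A^{(i)}$, with $N=|A|^k$, and with $\varepsilon/k^2$ in place of $\varepsilon$. Take $C=A$ to choose $j_2$, then $C=A+j_2\cdot A$ to choose $j_3$, and so on. Each of the $k-1$ steps multiplies the size by at least $|A|^{1-\varepsilon/k}$. The final sum set has at least $|A|^{k-\varepsilon}$ elements. ∎

## References

[AGKN] V. Anantharam, A. Gohari, S. Kamath, C. Nair, *On maximal correlation, hypercontractivity, and the data processing inequality studied by Erkip and Cover*, arXiv:1304.6133.

[BC] J. Bourgain, M.-C. Chang, *On the size of k-fold sum and product sets of integers*, J. Amer. Math. Soc. 17 (2004).

[BSSZ] T. Bloom, W. Sawin, C. Schildkraut, D. Zhelezov, *The sum-product conjecture is false for real numbers*, arXiv:2605.28781.

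[Co] A. Cohen, *Moderate-doubling sets in $\mathbb F_2^n$ intersect subspaces*, preprint, 2025.

[CSWZ] A. Cohen, P. Shmerkin, H. Wang, D. Zakharov, *Spread-out Furstenberg sets II*, arXiv:2610.13682.

[Cu] A. Cushman, *A note on the sum-product problem and the convex sumset problem*, arXiv:2512.13849.

[El] G. Elekes, *On the number of sums and products*, Acta Arith. 81 (1997).

[ER] G. Elekes, I. Ruzsa, *Few sums, many products*, Studia Sci. Math. Hungar. 40 (2003).

[ES] P. Erdős, E. Szemerédi, *On sums and products of integers*, Studies in Pure Mathematics, Birkhäuser, 1983.

[FHZ] S. Fang, D. He, X. Zhu, *Products of translates: bounds and constructions*, arXiv:2611.30174.

[GGMT] W. T. Gowers, B. Green, F. Manners, T. Tao, *On a conjecture of Marton*, Ann. of Math. 201 (2025).

[GS] M. Garaev, C.-Y. Shen, *On the size of the set A(A+1)*, Math. Z. 265 (2010).

[KV] V. Kaimanovich, A. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983).

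[LS] B. Liu, C.-Y. Shen, *Intersection between pencils of tubes, discretized sum-product, and radial projections*, arXiv preprint, 2020.

[MRS] B. Murphy, O. Roche-Newton, I. Shkredov, *Variations on the sum-product problem*, arXiv:1312.6438.

[Mu] A. Mudgal, *An Elekes–Rónyai theorem for sets with few products*, Int. Math. Res. Not. (2024).

[OA] OpenAI, *The weak pinned planar distance theorem*, preprint, github.com/openai/math, 2026.

[OS] T. Orponen, P. Shmerkin, *Spread-out Furstenberg sets I: the sticky case*, arXiv:2610.13677.

[PZ] D. Pálvölgyi, D. Zhelezov, *Query complexity and the polynomial Freiman–Ruzsa conjecture*, Adv. Math. 392 (2021).

[RSW] O. Roche-Newton, C. Schildkraut, A. Warren, *More sum-product type counterexamples: products with shifts and AA+A*, arXiv:2606.24583.

[RW] O. Roche-Newton, A. Warren, *Improved bounds for pencils of lines*, arXiv:1805.09188.

[So] J. Solymosi, *Bounding multiplicative energy by the sumset*, Adv. Math. 222 (2009).

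[SW] S. Stevens, A. Warren, *On sum sets and convex functions*, Electron. J. Combin. 29 (2022).

[ZWZ] K. Zhang, Y. Wang, Y. Zeng, *A refined sum-product estimate via higher energies*, arXiv:2609.25711.
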